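\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\RI}{\mathbf{R}}
\newcommand{\ZI}{\mathbf{Z}}
\newcommand{\CI}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{|#1|}

\title[Isoperimetric constants of a hyperbolic group]{Uniform exactness, isoperimetric constants, and the spectral radii of a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The isoperimetric constants of the Cayley graphs of a hyperbolic group $\G$ are proved to form a well-ordered set. In particular, their infimum is attained by some generating set. The same holds for the bottom of the spectrum of the Laplacian. For a fixed number of generators, the spectral radii of the simple random walks on $\G$ admit no strictly increasing sequence, and if $\G$ is non-elementary, each value occurs for only finitely many generating tuples up to automorphism.

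These results follow from the uniform exactness of hyperbolic groups, which we establish first: the Cayley graphs of all the $k$-tuples of elements of $\G$ have property A with the same constants. As a further consequence, every convergent sequence of marked subgroups of $\G$ converges strongly.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has one isoperimetric constant for each of its Cayley graphs. Whether these numbers vanish depends only on the group, but their values depend on the generators, and little is known about the set that they form. In this paper we study that set for word hyperbolic groups.

Let $\G$ be a group and $S$ a finite subset of $\G$. The two quantities that concern us are the edge isoperimetric constant and the bottom of the spectrum of the Laplacian,
\[
h(S)=\inf_A\frac{\sum_{s\in S}\abs{As\,\triangle\, A}}{\abs A},
\qquad
\lambda(S)=\inf_f\frac{\sum_{s\in S}\sum_{x\in\G}\abs{f(xs)-f(x)}^2}{\sum_{x\in\G}\abs{f(x)}^2}.
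\]
Here $A$ ranges over the non-empty finite subsets of $\G$ and $f$ over the non-zero finitely supported functions. The spectral radius $\rho(S)$ of the simple random walk is given by $\lambda(S)=2\abs S(1-\rho(S))$. The infimum of $h(S)$ over all generating sets need not be attained: it is zero for some non-amenable groups, by work of Osin \cite{Osin} and of Arzhantseva, Burillo, Lustig, Reeves, Short and Ventura \cite{Arj}. For a non-elementary hyperbolic group it is positive. This follows from a theorem of Koubi \cite{Koubi}; see \cite{Arj,Shalom}.

Much more is known about a third quantity, the exponential growth rate. Fujiwara and Sela \cite{FS} proved that the growth rates of a non-elementary hyperbolic group form a well-ordered set, and that each of them is realized by finitely many generating sets up to automorphism. The existence of a smallest growth rate answered a question of de la Harpe. Fujiwara \cite{Fuj} has extended the well-ordering to many acylindrically hyperbolic groups, and Fujiwara and Tanaka \cite{FT} have recently studied how the drift of a random walk depends on the generators. To our knowledge, the analogous questions for $h$ and $\lambda$ were open, including the existence of a minimum.

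Our main result (Theorem \ref{main}) is that for every hyperbolic group $\G$, with or without torsion, the two sets
\[
\{h(S)\,;\ S\subset\G\text{ finite}\}
\qquad\text{and}\qquad
\{\lambda(S)\,;\ S\subset\G\text{ finite}\}
\]
are well ordered. The size of $S$ is not restricted, and $S$ need not generate $\G$. Thus every finitely generated subgroup of $\G$ has a Cayley graph of least isoperimetric constant.

The general plan is that of \cite{FS}. A sequence of generating sets of bounded size subconverges to a limit group, which maps onto almost all of its terms, and one has to show that the invariant is continuous along the sequence. Fujiwara and Sela obtain continuity of the growth rate by constructing many words with distinct images, using an action on a real tree. For $h$ and $\lambda$ one has to control all finite subsets of $\G$, however large, and a different argument is needed.

We give it in Section \ref{exact}. We prove there that for all $k$ and $\eps$ there is a number $R$ with the following property: for \emph{any} $k$ elements of $\G$, every finite subgraph of the associated Cayley graph can be cut at random into pieces of at most $R$ vertices, each edge being cut with probability at most $\eps$. For one fixed generating set, this is a form of the exactness of hyperbolic groups, which is due to Adams \cite{Adams}. The point is that $R$ does not depend on the $k$ elements. Uniform exactness was introduced by Ozawa \cite{Ozawa}, who proved it for a class of groups that includes the free groups and their limit groups, and who showed that it turns convergence of marked groups into strong convergence. As far as we know, general hyperbolic groups had not been treated. Our proof is elementary and does not use the results of \cite{Ozawa}.

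Continuity, and with it the well-ordering for a bounded number of generators, is deduced in Section \ref{bounded}. For growth rates this would be the end of the argument, since they tend to infinity with the number of generators \cite{AL}. Isoperimetric constants do not. We show in Section \ref{general} that if $\abs{S_n}\to\infty$ while $h(S_n)$ or $\lambda(S_n)$ stays bounded, then a subsequence of these numbers converges from below to an even integer. This completes the proof of the main result. Section \ref{consequences} contains the finiteness theorem for spectral radii, a lower bound on the order type, and the application to strong convergence.

\section{The uniform exactness of hyperbolic groups}\label{exact}

In this section, we define random cuts of finite graphs and prove that the Cayley graphs of a hyperbolic group can be cut uniformly.

Throughout the paper $\G$ is a hyperbolic group. We fix once and for all a word length $\abs{\cdot}$ on $\G$, and write $d(x,y)=\abs{x^{-1}y}$. The Gromov product is
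\[
(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big),\qquad (x|y)=(x|y)_1 .
\]
We fix an integer $\delta\geq1$ such that
\begin{equation}\label{hyp}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for all }x,y,z,w\in\G.
\end{equation}

Let $S=(s_1,\dots,s_k)$ be an arbitrary $k$-tuple of elements of $\G$. We denote by $X_S$ the graph with vertex set $\G$ in which $x$ is joined to $xs_i$ for each $i$, and by $d_S$ its graph distance, which may be infinite. Let $B_r$ be the set of products of at most $r$ of the elements $s_i^{\pm1}$. It has at most $(2k+1)^r$ elements. Lengths and Gromov products always refer to the fixed metric $d$, and never to $d_S$.

\begin{definition}
An \emph{$\eps$-cut} of a finite graph $Y$ is a random set of edges that contains any given edge with probability at most $\eps$. The \emph{pieces} of the cut are the connected components of the graph that remains when these edges are removed.
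\end{definition}

If we apply an $\eps'$-cut to each piece of an $\eps$-cut, we obtain an $(\eps+\eps')$-cut.

\begin{theorem}\label{cut}
For every $k\geq1$ and $\eps>0$ there is an integer $R$ such that, for every $S\in\G^k$, every finite subgraph of $X_S$ has an $\eps$-cut whose pieces have at most $R$ vertices.
\end{theorem}

The proof has two steps. We first cut the graph so that the length function takes few values on each piece, and we then treat the graphs with few lengths. Both steps use the following lemma, which rests on a standard rounding procedure (see \cite{KT}).

\begin{lemma}\label{round}
For every $K\geq 1$ and $\eps>0$ there is an integer $R$ such that the following holds for every finite graph $Y$ with vertex set $V$.
\begin{enumerate}
\item Let $t:V\to\RI$, and let $C\subset\RI$ have at most $K$ elements. Assume that every edge can be written $\{x,y\}$ with $t(y)=\pm t(x)+c$ for some sign and some $c\in C$. Then $Y$ has an $\eps$-cut such that $t$ takes at most $R$ values on each piece.
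\item Let $\pi:V\to\G$ satisfy $d(\pi(x),\pi(y))\leq4\delta$ for every edge $\{x,y\}$. Then $Y$ has an $\eps$-cut such that $\pi$ takes at most $R$ values on each piece.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we first attach to the vertices finitely supported probability measures $\mu_x$ with two properties: $\norm{\mu_x-\mu_y}_1\leq\eps$ along edges, and the given function takes at most $R$ values on any set of vertices whose measures have a common atom.

For (1), write $C=\{c_1,\dots,c_K\}$, with repetitions if necessary. The group $W=\ZI^K\rtimes\{\pm1\}$ acts on $\RI$ by $(m,\pm1)\cdot t=\pm t+\sum_i m_ic_i$. It is amenable, so it has a finite subset $\Phi$ with $\abs{\Phi\gamma\,\triangle\,\Phi}\leq\eps\abs\Phi$ for the $2K$ elements $\gamma=(e_i,\pm1)$. This set depends only on $K$ and $\eps$. Let $\mu_x$ be the law of $w\cdot t(x)$, where $w$ is uniform in $\Phi$. If $q$ is an atom of $\mu_x$, then $t(x)\in\Phi^{-1}\cdot q$, so both properties hold.

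For (2), we use that $\G$ has property A (\cite{Adams}; see \cite[Chapter 5]{BO}). That is, there are a radius $r$ and probability measures $\nu_g$, supported in the $d$-ball of radius $r$ about $g\in\G$, such that $\norm{\nu_g-\nu_{g'}}_1\leq\eps$ whenever $d(g,g')\leq4\delta$. We take $\mu_x=\nu_{\pi(x)}$.

Now let $Q$ be the union of the supports, and let $D_x=\{(q,u)\in Q\times[0,1]\,;\ u<\mu_x(q)\}$. Draw independent uniform points of $Q\times[0,1]$, and label $x$ by the first coordinate of the first point that falls in $D_x$. Cut the edges whose endpoints have different labels. If $\{x,y\}$ is cut, then the first point to fall in $D_x\cup D_y$ lies in $D_x\,\triangle\, D_y$. This has probability at most $\norm{\mu_x-\mu_y}_1$. The measures attached to the vertices of one piece have their label as a common atom.
\end{proof}

The increments $\abs{xs_i}-\abs x$ can take arbitrarily many values when the $s_i$ are long. We shall see that they are confined to a set of bounded size, except near the places where the Gromov product is almost locally minimal. Near those places the length, measured from the minimum, changes by one of boundedly many translations and reflections.

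\begin{lemma}\label{lengths}
For every $k$ and $\eps>0$ there is an integer $N$ such that, for every $S\in\G^k$, every finite subgraph $Y$ of $X_S$ has a $3\eps$-cut for which $\abs\cdot$ takes at most $N$ values on each piece.
\end{lemma}

\begin{proof}
Fix an integer $n\geq1/\eps$. Let $C$ be the set of all numbers
\[
\pm\abs{g_1}\pm\abs{g_2}\pm\abs{g_3}+e,\qquad g_1,g_2,g_3\in B_{2n+1},\quad e\in\tfrac12\ZI,\quad\abs e\leq10\delta .
\]
Its cardinality is bounded in terms of $k$, $n$ and $\delta$. For $x\in\G$ and $r\geq1$ put
\[
m_r(x)=\min\{(u|v)\,;\ u,v\in xB_r\},
\]
and let
\[
Z=\{z\in\G\,;\ m_{2n}(z)\geq m_1(z)-2\delta\}.
\]
Choose $r$ uniformly in $\{0,\dots,n-1\}$. Call $x$ \emph{near} if $d_S(x,Z)\leq r$, and \emph{far} otherwise. Cut the edges of $Y$ that join a near vertex to a far one. A given edge is cut for at most one value of $r$, so this is an $\eps$-cut.

If $x$ is far, set $a(x)=0$. If $x$ is near, choose $z(x)\in Z$ with $d_S(x,z(x))\leq r$, and set $a(x)=m_1(z(x))$. In both cases let $t(x)=\abs x-a(x)$. We claim that every remaining edge $\{x,y\}$ satisfies
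\begin{equation}\label{moves}
a(y)\in a(x)+C\qquad\text{and}\qquad t(y)\in\pm t(x)+C .
\end{equation}

Suppose that $x$ and $y$ are far. The first condition is trivial. Since $x\notin Z$, there are $u,v\in xB_{2n}$ with
\[
(u|v)<m_1(x)-2\delta\leq(x|y)-2\delta .
\]
By \eqref{hyp}, after exchanging $u$ and $v$ if necessary, we have $(x|u)\leq(u|v)+\delta<(x|y)-\delta$. Two more applications of \eqref{hyp} to the points $x,y,u$ then give $\abs{(x|u)-(y|u)}\leq\delta$. In other words,
\[
\abs y-\abs x=d(y,u)-d(x,u)+e
\]
for an integer $e$ with $\abs e\leq2\delta$. As $x^{-1}u$ and $y^{-1}u$ lie in $B_{2n+1}$, this proves \eqref{moves}.

Suppose now that $x$ and $y$ are near, and write $z=z(x)$, $z'=z(y)$. We have $d_S(z,z')\leq2n-1$, so $z'B_1\subset zB_{2n}$ and
\[
m_1(z')\geq m_{2n}(z)\geq m_1(z)-2\delta .
\]
By symmetry $\abs{a(x)-a(y)}\leq2\delta$, which gives the first condition. For the second, put $\tau(w)=\abs w-a(x)$ for $w\in\G$, so that
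\begin{equation}\label{tau}
\tau(w)+\tau(w')=d(w,w')+2\big((w|w')-a(x)\big)\qquad\text{for all }w,w'\in\G .
\end{equation}
Choose $u,v\in zB_1$ with $(u|v)=a(x)$. Then $\tau(u)+\tau(v)=d(u,v)$. The points $x,y,u,v$ all lie in $zB_{2n}$ and $z\in Z$, so their Gromov products are at least $a(x)-2\delta$. On the other hand, \eqref{hyp} shows that one of $(x|u)$, $(x|v)$ is at most $a(x)+\delta$, and likewise for $y$. By \eqref{tau} there are therefore $w,w'\in\{u,v\}$ with
\[
\abs{\tau(x)+\tau(w)-d(x,w)}\leq4\delta,\qquad\abs{\tau(y)+\tau(w')-d(y,w')}\leq4\delta .
\]
Up to an integer of absolute value at most $8\delta$, the number $\tau(y)$ is thus equal to
\[
\begin{cases}
\ \ \tau(x)+d(y,w)-d(x,w)&\text{if }w=w',\\
-\tau(x)+d(x,w)+d(y,w')-d(u,v)&\text{if }w\neq w'.
\end{cases}
\]
All these distances are lengths of elements of $B_{n+1}$. Since $t(x)=\tau(x)$ and $t(y)=\tau(y)+a(x)-a(y)$, we obtain \eqref{moves}.

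We now apply Lemma \ref{round}(1) twice, to the function $a$ and to the function $t$. The result is a $3\eps$-cut of $Y$ such that $a$ and $t$ each take at most $R$ values on every piece, where $R$ depends only on $k$, $\eps$ and $\G$. Their sum $\abs\cdot$ takes at most $R^2$ values.
\end{proof}

\begin{lemma}\label{few}
For every $k$, $N$ and $\eps>0$ there is an integer $R$ with the following property. If $S\in\G^k$ and $Y$ is a finite subgraph of $X_S$ on which $\abs\cdot$ takes at most $N$ values, then $Y$ has a $2\eps$-cut whose pieces have at most $R$ vertices.
\end{lemma}

\begin{proof}
We may assume that $Y$ has no isolated vertex. Call $(x|y)$ the \emph{level} of the edge $\{x,y\}$. It is determined by $\abs x$, $\abs y$ and $d(x,y)$, so there are at most $M=kN^2$ different levels. For $r\geq0$, let $\ell_r(x)$ be the least level of an edge of $Y$ that has an endpoint within distance $r$ of $x$ in $Y$. This is a non-increasing function of $r$, and it decreases fewer than $M$ times. For an edge $\{x,y\}$ we have
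\[
\ell_{r+1}(x)\leq\ell_r(y)\qquad\text{and}\qquad\ell_{r+1}(y)\leq\ell_r(x).
\]
Hence $\ell_r(x)=\ell_r(y)$ unless one of the two functions decreases between $r$ and $r+1$, which happens for fewer than $2M$ values of $r$. Fix an integer $n\geq2M/\eps$, choose $r$ uniformly in $\{0,\dots,n-1\}$, and cut the edges along which $\ell_r$ changes. This is an $\eps$-cut.

Let $Y'$ be one of its pieces, let $\ell$ be the value of $\ell_r$ on $Y'$, and let $i=\lfloor\ell\rfloor$. Every edge of $Y$ at a vertex $x$ of $Y'$ has level at least $\ell$, and in particular $\abs x\geq i$. Let $\pi(x)$ be the point at distance $i$ from $1$ on a $d$-geodesic from $1$ to $x$. For an edge $\{x,y\}$ of $Y'$, \eqref{hyp} gives
\[
(\pi(x)|\pi(y))\geq\min\{(\pi(x)|x),(x|y),(y|\pi(y))\}-2\delta=i-2\delta,
\]
that is, $d(\pi(x),\pi(y))\leq4\delta$. By Lemma \ref{round}(2), $Y'$ has an $\eps$-cut such that $\pi$ takes a bounded number of values on each piece. It remains to bound the size of the fibers of $\pi$ on $Y'$. For this it suffices to bound the number of values of $x^{-1}\pi(x)$.

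Let $x$ be a vertex of $Y'$ and put $q=\abs x-i$. There is an edge $\{u,v\}$ of level $\ell$ with $u,v\in xB_n$, and by \eqref{hyp} we may assume that $(x|u)\leq\ell+\delta$. Then
\[
(1|u)_x=\abs x-(x|u)\geq q-2\delta,\qquad(\pi(x)|1)_x=q,
\]
whence $(\pi(x)|u)_x\geq q-3\delta$. The elements $w=x^{-1}\pi(x)$ and $g=x^{-1}u\in B_n$ therefore satisfy
\[
\abs w=q,\qquad(w|g)\geq q-3\delta .
\]
If $w$ and $w'$ satisfy these conditions for the same pair $(q,g)$, then $(w|w')\geq q-4\delta$, so $d(w,w')\leq8\delta$. There are at most $N$ possibilities for $q$ and at most $(2k+1)^n$ for $g$. Thus $x^{-1}\pi(x)$ takes at most $N(2k+1)^nb$ values on $Y'$, where $b$ is the cardinality of a $d$-ball of radius $8\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Apply Lemma \ref{lengths}, and then Lemma \ref{few} to each piece, both with $\eps/5$ in place of $\eps$.
\end{proof}

\section{A bounded number of generators {\em via} limit groups}\label{bounded}

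In this section, we show that the isoperimetric constant is continuous along sequences of $k$-tuples in $\G$, and deduce that its values on $\G^k$ are well ordered.

It costs nothing to treat all exponents at once, so we fix $p\in[1,\infty)$. For a group $G$, an element $g\in G$ and a finitely supported function $f:G\to\RI$, let
\[
\cE_g(f)=\sum_{x\in G}\abs{f(xg)-f(x)}^p .
\]
For a tuple $S=(s_1,\dots,s_k)$ in $G$, put
\[
\cE_S(f)=\sum_{i=1}^k\cE_{s_i}(f),\qquad\lambda_p(S)=\inf_{f\neq0}\frac{\cE_S(f)}{\norm f_p^p}.
\]
A finite set is regarded as a tuple without repetitions. Then $\lambda_2=\lambda$, and $\lambda_1=h$ by the co-area formula. In the infimum we may assume that $f\geq0$. By splitting $f$ along left cosets, we may also assume that it is supported in $\langle S\rangle$.

For non-negative unit vectors $f,f'$ of $\ell^p(G)$, H\"older's inequality gives
\begin{equation}\label{mazur}
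\norm{f^{p/2}-f'^{\,p/2}}_2^2\leq\norm{f^p-f'^{\,p}}_1\leq2p\,\norm{f-f'}_p .
\end{equation}
Together with the criteria of F\o lner and Reiter, this shows that $\lambda_p(S)=0$ exactly when $\langle S\rangle$ is amenable.

The constant $\lambda_p$ does not increase under a homomorphism $\varphi$. Indeed, the function $\bar f(y)=(\sum_{\varphi(x)=y}\abs{f(x)}^p)^{1/p}$ has the same norm as $f$, and $\cE_{\varphi(g)}(\bar f)\leq\cE_g(f)$ by Minkowski's inequality.

Let $\lambda_p^R(S)$ be the same infimum, restricted to the functions supported in the ball $B_R$ of $S$. It depends only on which words of length at most $2R+1$ in $S$ are trivial, and it decreases to $\lambda_p(S)$ as $R\to\infty$. In a hyperbolic group the convergence is uniform. The argument is the usual passage from sparsification to localization \cite{CTWY,BNSWW}.

\begin{proposition}\label{local}
For every $k$ and $\eps>0$ there is an integer $R$ such that
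\[
\lambda_p(S)\leq\lambda_p^R(S)\leq\lambda_p(S)+2k\eps\qquad\text{for all }S\in\G^k .
\]
\end{proposition}

\begin{proof}
Take $R$ from Theorem \ref{cut}. Given $f\neq0$, apply that theorem to the subgraph of $X_S$ induced on the support of $f$, and let $f_P$ be the restriction of $f$ to a piece $P$, extended by zero. A pair $(x,xs_i)$ contributes equally to $\cE_S(f)$ and to $\sum_P\cE_S(f_P)$, unless its two points lie in different pieces. In that case it contributes $\abs{f(x)}^p+\abs{f(xs_i)}^p$ to the second sum. Hence
\[
\bE\sum_P\cE_S(f_P)\leq\cE_S(f)+2k\eps\norm f_p^p,\qquad\sum_P\norm{f_P}_p^p=\norm f_p^p .
\]
So some piece of some outcome satisfies
\[
\frac{\cE_S(f_P)}{\norm{f_P}_p^p}\leq\frac{\cE_S(f)}{\norm f_p^p}+2k\eps .
\]
This piece is connected and has at most $R$ vertices, so one of its left translates lies in $B_R$.
\end{proof}

A \emph{marked group} $(L,S)$ is a group with a generating $k$-tuple. A sequence $S_n\in\G^k$ \emph{converges} to $(L,S)$ if, for every word $w$ in the free group $F_k$, the equalities $w(S_n)=1$ and $w(S)=1$ are equivalent for all large $n$. By a diagonal argument, every sequence in $\G^k$ has a convergent subsequence.

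We shall use that hyperbolic groups are \emph{equationally Noetherian}: every set of words in $F_k$ has a finite subset with the same solutions in $\G^k$. This is a theorem of Sela \cite{Sela} for torsion-free groups, and of Weidmann and Reinfeldt \cite{WR} in general.

\begin{theorem}\label{continuity}
Let $S_n\in\G^k$ converge to $(L,S)$. Then $\lambda_p(S_n)\to\lambda_p(S)$. Moreover, for all large $n$ the assignment $S\mapsto S_n$ defines a homomorphism $\varphi_n:L\to\G$, and $\lambda_p(S_n)\leq\lambda_p(S)$.
\end{theorem}

\begin{proof}
The relations of $L$ have the same solutions in $\G^k$ as finitely many of them, and $S_n$ satisfies these for large $n$. This gives $\varphi_n$ and the last inequality. Given $\eps>0$, let $R$ be as in Proposition \ref{local}. For large $n$,
\[
\lambda_p(S_n)\geq\lambda_p^R(S_n)-2k\eps=\lambda_p^R(S)-2k\eps\geq\lambda_p(S)-2k\eps .\qedhere
\]
\end{proof}

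\begin{corollary}\label{fixedk}
For every $k$, the set $\{\lambda_p(S)\,;\ S\in\G^k\}$ is well ordered.
\end{corollary}

\begin{proof}
By Theorem \ref{continuity}, every sequence in this set has a convergent subsequence whose terms do not exceed its limit. A strictly decreasing sequence has no such subsequence.
\end{proof}

\begin{remark}
It is essential that the tuples lie in one fixed hyperbolic group. The free group of rank two is a limit of finite marked groups, and for all of these $\lambda_p$ vanishes.
\end{remark}

\section{The case of arbitrary finite subsets}\label{general}

In this section, we describe the large sets $S$ for which $\lambda_p(S)$ is bounded, and prove the main theorem. We assume that $\G$ is non-elementary, as otherwise $\lambda_p$ is identically zero.

\subsection{Elementary subgroups}
A subgroup of $\G$ is \emph{elementary} if it is virtually cyclic, finite groups included. We need four facts. The first three are standard (see \cite{GH,Ol}). The last one is due to Delzant \cite{Delzant}; see also \cite{DGO}.
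\begin{enumerate}
\item[(a)] The finite subgroups of $\G$ have order at most some integer $N_0$.
\item[(b)] Every non-elementary subgroup contains a free group of rank two.
\item[(c)] Every infinite elementary subgroup $H$ lies in a unique maximal elementary subgroup $E$. The group $E$ contains the normalizer of $H$ and every elementary subgroup that contains $H$. It maps with finite kernel onto $\ZI$ or onto the infinite dihedral group.
\item[(d)] There is an integer $N_1\geq1$ such that, for every $g\in\G$ of infinite order, the normal closure of $g^{N_1}$ in $\G$ is a free group.
\end{enumerate}

\subsection{Almost invariant functions}
The first lemma below can also be derived from \cite{AL}. We deduce it from the previous section.

\begin{lemma}\label{gap}
There is $\eta>0$ such that, for every finitely supported $f$ with $\norm f_p=1$, the set $U=\{g\in\G\,;\ \cE_g(f)<\eta\}$ generates an elementary subgroup.
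\end{lemma}

\begin{proof}
Let $k=N_0+2$. By Corollary \ref{fixedk}, $\lambda_p$ has a least positive value on $\G^k$, and we define $\eta$ by letting this value be $k\eta$. Then $\lambda_p$ vanishes on $U^k$, so by (b) any $k$ elements of $U$ generate an elementary subgroup. This proves the lemma if $\abs U\leq k$. Otherwise, $N_0+1$ distinct elements of $U$ generate an infinite elementary subgroup $H$. For each $g\in U$ the group $\langle H,g\rangle$ is elementary, so $U$ lies in the maximal elementary subgroup containing $H$.
\end{proof}

The second lemma says that a function which is almost invariant under an element of infinite order is almost disjoint from most of its other translates.

\begin{lemma}\label{disjoint}
Let $f_n\geq0$ be finitely supported functions with $\norm{f_n}_p=1$, and let $g_n\in\G$ be elements of infinite order with $\cE_{g_n}(f_n)\to0$. Let $E_n$ be the maximal elementary subgroup containing $g_n$, and let $t_n\notin E_n$. Then $\liminf_n\cE_{t_n}(f_n)\geq2$.
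\end{lemma}

\begin{proof}
Put $a_n=g_n^{N_1}$ and $b_n=t_na_nt_n^{-1}$. If these elements commuted, (b) and (c) would give $t_nE_nt_n^{-1}=E_n$, and then $t_n\in E_n$. So they do not commute. They lie in a free group by (d), hence they form a basis of a free group of rank two.

Let $\sigma$ be the right regular representation of $\G$. Consider the unit vectors $u_n=f_n^{p/2}$ and $v_n=\sigma(t_n)u_n$ of $\ell^2(\G)$. By \eqref{mazur},
\[
\norm{\sigma(b_n)v_n-v_n}_2=\norm{\sigma(a_n)u_n-u_n}_2\longrightarrow0 .
\]
Fix $J\geq1$, and let $P_n=\frac1J\sum_{j=1}^J\sigma(a_n^j)$ and $Q_n=\frac1J\sum_{j=1}^J\sigma(b_n^j)$. We claim that
\begin{equation}\label{pingpong}
\norm{P_nQ_n^*}\leq2J^{-1/2}.
\end{equation}
This norm can be computed in the left regular representation of the free group $\langle a_n,b_n\rangle$. Let $D$ be the set of reduced words that begin with $a_n^{\pm1}$, and let $\chi$ be the projection onto $\ell^2(D)$. The sets $b_n^jD$ are pairwise disjoint, and so are the translates of the complement of $D$ by the $a_n^j$. Thus $\norm{Q_n\chi}=\norm{P_n(1-\chi)}=J^{-1/2}$. Writing $P_nQ_n^*=P_n(1-\chi)Q_n^*+P_n\chi Q_n^*$ gives \eqref{pingpong}.

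It follows that
\[
\langle u_n,v_n\rangle=\langle P_n^*u_n,Q_n^*v_n\rangle+o(1)\leq2J^{-1/2}+o(1).
\]
As $J$ is arbitrary, $\langle u_n,v_n\rangle\to0$. Finally, for every $\theta>0$ there is a constant $C_\theta$ such that
\[
\abs{\alpha-\beta}^p\geq(1-\theta)(\alpha^p+\beta^p)-C_\theta(\alpha\beta)^{p/2}\qquad\text{for all }\alpha,\beta\geq0 .
\]
Indeed, the last term is not needed when one of $\alpha,\beta$ is small compared with the other, and in the remaining range it makes the right side negative if $C_\theta$ is large. Summing over $\G$, we get
\[
\cE_{t_n}(f_n)\geq2(1-\theta)-C_\theta\langle u_n,v_n\rangle,
\]
and the lemma follows.
\end{proof}

\subsection{The well-ordering}
\begin{proposition}\label{large}
Let $S_n\subset\G$ be finite sets such that $\abs{S_n}\to\infty$ and $\lambda_p(S_n)$ is bounded. Then there is an integer $m\geq0$ such that, along a subsequence,
\[
\lambda_p(S_n)\leq2m\qquad\text{and}\qquad\lambda_p(S_n)\longrightarrow2m .
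\]
\end{proposition}

\begin{proof}
Choose $f_n\geq0$ with $\norm{f_n}_p=1$ and $\cE_{S_n}(f_n)\leq\lambda_p(S_n)+1/n$, and let $M$ be an upper bound for the numbers $\cE_{S_n}(f_n)$. The set $U_n=\{s\in S_n\,;\ \cE_s(f_n)<\eta\}$ omits at most $M/\eta$ elements of $S_n$. By Lemma \ref{gap} it generates an elementary subgroup, which by (a) is infinite for large $n$. Let $E_n$ be the maximal elementary subgroup containing it. After passing to a subsequence, $S_n\setminus E_n$ has a constant number $m$ of elements.

For fixed $n$, test $\lambda_p(S_n)$ on the normalized indicator functions of a F\o lner sequence of $E_n$. The contribution of $S_n\cap E_n$ tends to zero, and each element of $S_n\setminus E_n$ contributes exactly $2$. Hence $\lambda_p(S_n)\leq2m$.

For the lower bound, consider the $N_0+1$ elements $s$ of $S_n$ for which $\cE_s(f_n)$ is smallest. Each of them satisfies
\[
\cE_s(f_n)\leq\frac M{\abs{S_n}-N_0}\longrightarrow0,
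\]
so they belong to $E_n$ for large $n$. One of them, or a product of two of them, has infinite order. Otherwise their images in the cyclic or dihedral quotient of $E_n$ would lie in a subgroup of order at most two, and they would lie in a finite subgroup of $\G$, contrary to (a). We thus obtain $g_n\in E_n$ of infinite order with $\cE_{g_n}(f_n)\to0$. Lemma \ref{disjoint}, applied to each of the $m$ elements of $S_n\setminus E_n$, gives $\liminf_n\cE_{S_n}(f_n)\geq2m$.
\end{proof}

\begin{theorem}\label{main}
Let $\G$ be a hyperbolic group and $1\leq p<\infty$. Then the set
\[
\{\lambda_p(S)\,;\ S\subset\G\text{ finite}\}
\]
is well ordered. In particular, this holds for the isoperimetric constants $h(S)$ and for the spectral bottoms $\lambda(S)$.
\end{theorem}

\begin{proof}
Suppose that $\lambda_p(S_n)$ is strictly decreasing. Along a subsequence, $\abs{S_n}$ is either constant or tends to infinity. The first case contradicts Corollary \ref{fixedk}, and the second contradicts Proposition \ref{large}.
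\end{proof}

\begin{corollary}
Every finitely generated subgroup of a hyperbolic group has a finite generating set that minimizes $h$ among all its finite generating sets, and one that minimizes $\lambda$.
\end{corollary}

\section{Further consequences of uniform exactness}\label{consequences}

\subsection{Spectral radii}
For a $k$-tuple $S$, let $\rho(S)$ be the norm of $\frac1{2k}\sum_i(s_i+s_i^{-1})$ in the regular representation, so that $\lambda_2(S)=2k(1-\rho(S))$. We recall Kesten's theorem \cite{Kesten}: for a marked group $(L,S)$ and a homomorphism $\varphi$ defined on $L$, one has $\rho(\varphi(S))=\rho(S)$ if and only if $\ker\varphi$ is amenable.

\begin{theorem}\label{radii}
Let $\G$ be a hyperbolic group and $k\geq1$. The set $\{\rho(S)\,;\ S\in\G^k\}$ contains no strictly increasing sequence. For every $\rho_0<1$, the tuples $S\in\G^k$ with $\rho(S)=\rho_0$ define only finitely many marked groups $(\langle S\rangle,S)$ up to isomorphism. In particular, those that generate $\G$ form finitely many orbits under $\mathrm{Aut}(\G)$.
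\end{theorem}

\begin{proof}
The first assertion is Corollary \ref{fixedk} for $p=2$. Suppose that $S_n\in\G^k$ define pairwise non-isomorphic marked groups with $\rho(S_n)=\rho_0$. We may assume that $S_n$ converges to $(L,S)$ and that all the homomorphisms $\varphi_n$ of Theorem \ref{continuity} are defined. That theorem gives $\rho(S)=\rho_0$. By Kesten's theorem, each $\ker\varphi_n$ lies in the largest amenable normal subgroup $A$ of $L$.

The group $\langle S_n\rangle$ is non-elementary, because $\rho_0<1$. By (b) and (c), its amenable normal subgroup $\varphi_n(A)$ is finite, so it has order at most $N_0$. Since $\varphi_n$ is eventually injective on each finite subset of $L$, it follows that $\abs A\leq N_0$, and then that $\varphi_n$ is eventually injective on $A$. Thus $\ker\varphi_n$ is trivial for large $n$. The corresponding marked groups are all isomorphic to $(L,S)$, a contradiction.
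\end{proof}

\begin{example}
Let $a,b$ be a basis of $F_2$. If $S$ consists of $a$, $b$ and any other powers of $b$, then $h(S)=2$. The lower bound is the isoperimetric constant of the $4$-regular tree, and long intervals in $\langle b\rangle$ give the upper bound. The triples $(a,b,b^j)$ therefore show that the finiteness statement of Theorem \ref{radii} has no analogue for $h$. The sets $\{a,b,b^2,\dots,b^j\}$ satisfy $0<\lambda\leq2$, so their spectral radii tend to $1$ from below. Hence $k$ must be fixed in the first assertion.
\end{example}

\subsection{The order type}
The following is the counterpart of a result of \cite{FS} on growth rates, and the proof is the same once continuity is known.

\begin{proposition}
If $\G$ is non-elementary, then the order type of $\{\lambda(S)\,;\ S\subset\G\text{ finite}\}$ is at least $\omega^\omega$.
\end{proposition}

\begin{proof}
For $j\geq2$, let $W_j$ be the set of values of $\lambda$ on the finite generating sets of $F_j$. Since $F_j$ embeds in $\G$, it is a subset of the set in question. The group $F_{j+1}$ has a sequence of surjections onto $F_j$ that is eventually injective on each finite set, and their kernels are non-amenable. By Theorem \ref{continuity} and Kesten's theorem, every point of $W_{j+1}$ is a limit of strictly smaller points of $W_j$. By induction, every interval with right endpoint in $W_j$, $j\geq3$, contains a subset of $W_2$ of order type at least $\omega^{j-2}$.
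\end{proof}

\subsection{Strong convergence}
For $z=\sum_wz_w\,w\in\CI[F_k]$ and a $k$-tuple $S$ in a group, let $\norm{z(S)}$ be the norm of $\sum_wz_w\,w(S)$ in the regular representation. For free groups the next statement is due to Ozawa \cite{Ozawa}, as is its derivation from uniform exactness.

\begin{corollary}
Let $\G$ be a hyperbolic group, and let $S_n\in\G^k$ converge to $(L,S)$. Then $\norm{z(S_n)}\to\norm{z(S)}$ for every $z\in\CI[F_k]$.
\end{corollary}

\begin{proof}
For a $k$-tuple $T$, let $z(T)$ act by the right regular representation, and let $\norm{z(T)}_R$ be the norm of its compression to the ball $B_R$ of $T$. This number depends only on the relations of $T$ of bounded length, and it increases to $\norm{z(T)}$ as $R\to\infty$. It suffices to show that the convergence is uniform in $T\in\G^k$.

Let $\xi,\zeta\in\ell^2(\G)$ be finitely supported unit vectors. Apply Theorem \ref{cut} to the tuple formed by the elements $w(T)$ with $z_w\neq0$, and to the subgraph induced on the union of the two supports. Each piece $P$ has a left translate in the ball $B_R$ of $T$, where $R$ depends only on $z$, $\eps$ and $\G$. By the Cauchy--Schwarz inequality,
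\[
\bE\,\Big|\langle z(T)\xi,\zeta\rangle-\sum_P\langle z(T)\xi_P,\zeta_P\rangle\Big|\leq\eps\sum_w\abs{z_w},
\qquad
\sum_P\abs{\langle z(T)\xi_P,\zeta_P\rangle}\leq\norm{z(T)}_R .
\]
Hence $\norm{z(T)}\leq\norm{z(T)}_R+\eps\sum_w\abs{z_w}$.
\end{proof}

\appendix
\section{Relation to other definitions}

In this section, we translate our statements into two other common conventions.

Property A is usually formulated with probability measures rather than cuts; see \cite{BNSWW,Elek} for the relations between such conditions. In that language, Theorem \ref{cut} reads as follows.

\begin{proposition}
For every $k$ and $\eps>0$ there is an integer $R$ such that, for every $S\in\G^k$, there are probability measures $\mu_x$ on $xB_R$, $x\in\G$, with $\norm{\mu_x-\mu_{xs_i}}_1\leq2\eps$ for all $x$ and $i$.
\end{proposition}

\begin{proof}
Exhaust $X_S$ by finite subgraphs, and take a weak limit point of the cuts given by Theorem \ref{cut}. This is a random set of edges of $X_S$ that contains each edge with probability at most $\eps$ and leaves components of at most $R$ vertices. Let $\mu_x$ be the expectation of the uniform measure on the component of $x$.
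\end{proof}

Our definition of $h(S)$ counts one edge for each pair $(x,s)\in\G\times S$. One may prefer the simple Cayley graph of a symmetric set $S$ that does not contain $1$. Its isoperimetric constant is $h(S)/2$, and the bottom of the spectrum of its Laplacian is $\lambda(S)/2$. So Theorem \ref{main} also holds with that convention.

\begin{thebibliography}{00}

\bibitem{Adams} Adams S., ``Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups'', Topology 33, 765--783, \textit{1994}.

\bibitem{Arj} Arzhantseva G., Burillo J., Lustig M., Reeves L., Short H., Ventura E., ``Uniform non-amenability'', Adv. Math. 197, 499--522, \textit{2005}.

\bibitem{AL} Arzhantseva G., Lysenok I., ``A lower bound on the growth of word hyperbolic groups'', J. London Math. Soc. 73, 109--125, \textit{2006}.

\bibitem{BNSWW} Brodzki J., Niblo G., \v Spakula J., Willett R., Wright N., ``Uniform local amenability'', J. Noncommut. Geom. 7, 583--603, \textit{2013}.

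\bibitem{BO} Brown N., Ozawa N., ``$C^*$-algebras and finite-dimensional approximations'', Graduate Studies in Mathematics 88, Amer. Math. Soc., \textit{2008}.

\bibitem{CTWY} Chen X., Tessera R., Wang X., Yu G., ``Metric sparsification and operator norm localization'', Adv. Math. 218, 1496--1511, \textit{2008}.

\bibitem{DGO} Dahmani F., Guirardel V., Osin D., ``Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces'', Mem. Amer. Math. Soc. 245, no. 1156, \textit{2017}.

\bibitem{Delzant} Delzant T., ``Sous-groupes distingu\'es et quotients des groupes hyperboliques'', Duke Math. J. 83, 661--682, \textit{1996}.

\bibitem{Elek} Elek G., ``Uniform local amenability implies Property A'', Proc. Amer. Math. Soc. 149, 2573--2577, \textit{2021}.

\bibitem{Fuj} Fujiwara K., ``The rates of growth in an acylindrically hyperbolic group'', Groups Geom. Dyn. 19, \textit{2025}.

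\bibitem{FS} Fujiwara K., Sela Z., ``The rates of growth in a hyperbolic group'', Invent. Math. 233, 1427--1470, \textit{2023}.

\bibitem{FT} Fujiwara K., Tanaka R., ``Drift and joint minimal displacement for groups acting on hyperbolic spaces'', arXiv:2610.19787, \textit{2026}.

\bibitem{GH} Ghys \'E., de la Harpe P. (eds.), ``Sur les groupes hyperboliques d'apr\`es Mikhael Gromov'', Progress in Mathematics 83, Birkh\"auser, \textit{1990}.

\bibitem{Kesten} Kesten H., ``Symmetric random walks on groups'', Trans. Amer. Math. Soc. 92, 336--354, \textit{1959}.

\bibitem{KT} Kleinberg J., Tardos \'E., ``Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields'', J. ACM 49, 616--639, \textit{2002}.

\bibitem{Koubi} Koubi M., ``Croissance uniforme dans les groupes hyperboliques'', Ann. Inst. Fourier 48, 1441--1453, \textit{1998}.

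\bibitem{Ol} Ol'shanskii A., ``On residualing homomorphisms and $G$-subgroups of hyperbolic groups'', Internat. J. Algebra Comput. 3, 365--409, \textit{1993}.

\bibitem{Osin} Osin D., ``Weakly amenable groups'', Contemp. Math. 298, 105--113, \textit{2002}.

\bibitem{Ozawa} Ozawa N., ``Uniform amenability at infinity'', preprint.

\bibitem{Sela} Sela Z., ``Diophantine geometry over groups VII: the elementary theory of a hyperbolic group'', Proc. London Math. Soc. 99, 217--273, \textit{2009}.

\bibitem{Shalom} Shalom Y., ``Explicit Kazhdan constants for representations of semisimple and arithmetic groups'', Ann. Inst. Fourier 50, 833--863, \textit{2000}.

\bibitem{WR} Weidmann R., Reinfeldt C., ``Makanin--Razborov diagrams for hyperbolic groups'', Ann. Math. Blaise Pascal 26, 119--208, \textit{2019}.

\end{thebibliography}
\end{document}
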